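\documentclass[12pt,a4paper]{amsart}
\usepackage{a4wide}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{cor}[lem]{Corollary}
\newtheorem*{question*}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{rem}[lem]{Remark}

\newcommand{\clC}{\widehat{\mathbb C}}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}

\begin{document}

\title{The critical exponent of an arbitrary rational map}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that for every rational map $f$ of degree at least two, the least exponent of convergence of the Poincar\'e series over all base points equals the Hausdorff dimension $h$ of the radial Julia set. Nothing is assumed about the critical orbits. This is the counterpart of a theorem of Bishop and Jones on Kleinian groups. More precisely, some point of the Julia set has only $O(R^h)$ iterated preimages with derivative less than $R$, with an explicit constant which is sharp for $z^d$. The same order of growth holds in the mean on a set of positive measure for a conformal measure of exponent $h$.
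\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $f:\clC\to\clC$ be a rational map of degree $d\ge2$, with iterates $f^n$ and Julia set $J(f)$. Distances and norms of derivatives are taken in the spherical metric. The \emph{Poincar\'e series} of $f$ at a point $x\in\clC$ is
\[
\Xi(t,x)=\sum_{n=0}^\infty S_n(t,x),\qquad\text{where}\quad S_n(t,x)=\sum_{w\in f^{-n}(x)}|(f^n)'(w)|^{-t}
\]
for $t>0$, and $0^{-t}=\infty$. Following C.~McMullen \cite{McM}, we define the \emph{critical exponent} at $x$ and the critical exponent of $f$ by
\[
\delta(f,x)=\inf\{t>0:\Xi(t,x)<\infty\},\qquad \delta(f)=\inf_{x\in\clC}\delta(f,x),
\]
where $\inf\emptyset=\infty$.

These notions come from the theory of Kleinian groups. For a non-elementary group, S.~Patterson \cite{Pat} and D.~Sullivan \cite{Sul79} used the Poincar\'e series to construct a conformal measure whose exponent is the critical exponent $\delta$. Sullivan deduced that a hyperbolic ball of radius $\log R$ contains $O(R^\delta)$ points of a given orbit. C.~Bishop and P.~Jones \cite{BJ} proved that $\delta$ is the Hausdorff dimension of the radial limit set. None of these results needs a finiteness assumption on the group.

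Sullivan \cite{Sul83} carried conformal measures over to rational maps, and one part of the picture is known there in full generality. By the work of M.~Denker and M.~Urba\'nski \cite{DU}, F.~Przytycki \cite{Prz93} and McMullen \cite{McM}, the least exponent of a conformal measure, the hyperbolic dimension, and the Hausdorff dimension of the radial Julia set $J_r(f)$ are the same number (see Theorem~\ref{thm:h}). We denote it by $h=h(f)$. It can be smaller than the dimension of the whole Julia set \cite{AL22}.

It is easy to see that $\delta(f)\ge h$. The opposite inequality has been proved under various restrictions on the critical orbits. McMullen \cite{McM} treated geometrically finite maps, J.~Graczyk and S.~Smirnov \cite{GS} maps with a summability condition, and J.~Rivera-Letelier and W.~Shen \cite{RLS} maps whose pullbacks shrink at a sufficiently fast polynomial rate. A.~Avila and M.~Lyubich \cite{AL08}, working with base points outside the postcritical set, proved it for Feigenbaum maps and for a wider class of rational maps. They pointed out in \cite[\S1.1]{AL08} that the coincidence of the critical exponent with the other exponents and dimensions is not known in general. We consider the following form of this problem, which makes sense for every map, including those whose postcritical set is the whole sphere.

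\begin{question*}
Does $\delta(f)=h(f)$ hold for every rational map $f$?
\end{question*}

For an arbitrary map, the exponential growth rate $P(t)$ of the individual terms $S_n(t,x)$ is understood. Przytycki \cite{Prz99} showed that it is independent of $x$ outside a set of Hausdorff dimension zero, and that its first zero is $h$; see also \cite{PRS04}. That zero is called the Poincar\'e exponent in \cite{Prz99}, but it does not decide the convergence of the series. Indeed, unless $f$ satisfies the topological Collet--Eckmann condition, $P(t)=0$ for all $t\ge h$ (see \cite{PRS03}). A second difficulty is that a critical orbit may be dense in $J(f)$. In that case there is no disc meeting $J(f)$ on which all inverse branches are defined, and the usual distortion arguments are not available.

We answer the question affirmatively.

\begin{thmA}
For every rational map $f$ of degree at least two,
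\[
\delta(f)=h(f)=\dim_H J_r(f).
\]
The infimum defining $\delta(f)$ is attained on a dense subset of $J(f)$.
\end{thmA}

We know of no earlier proof even of the finiteness of $\delta(f)$ for all maps with $J(f)=\clC$. Theorem~A follows from an analogue of Sullivan's orbit counting estimate. Put
\[
N(x,R)=\#\{(n,w): n\ge0,\ f^n(w)=x,\ |(f^n)'(w)|<R\},\qquad L=\max_{J(f)}|f'|.
\]

\begin{thmB}
Let $f$ be a rational map of degree $d\ge2$. There exists a point $x_0\in J(f)$ such that $|(f^n)'(w)|\ge1$ whenever $f^n(w)=x_0$, and
\[
N(x_0,R)\le\frac{(LR)^h-1}{d-1}\qquad\text{for every }R\ge1.
\]
\end{thmB}

\begin{ex}
Let $f(z)=z^d$. Then $h=1$ and $L=d$. For $x\in J(f)$ and $d^n<R\le d^{n+1}$ we have $N(x,R)=(d^{n+1}-1)/(d-1)$. So the two sides of the inequality in Theorem~B agree in the limit as $R$ decreases to $d^n$.
\end{ex}

Let $\PP(f)$ be the closure of the union of the forward orbits of the critical values. Away from this set, the estimate spreads from one point to its neighbours.

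\begin{cor}\label{cor:post}
If $x$ lies in a component of $\clC\setminus\PP(f)$ which meets $J(f)$, then $N(x,R)=O(R^h)$ as $R\to\infty$.
\end{cor}

The situation is different when a critical orbit is dense in $J(f)$. For each $t$, the function $\Xi(t,\cdot)$ is then lower semicontinuous and infinite on a dense subset of $J(f)$, so $\delta(f,x)=\infty$ for Baire generic $x\in J(f)$. Our last result shows that good base points are nevertheless visible to a conformal measure.

\begin{thmC}
Let $f$ be a rational map of degree at least two.
\begin{itemize}
\item[\rm(a)] There exist an $h$-conformal measure $m$, a Borel set $E\subset J(f)$ with $m(E)>0$, and a constant $C$ such that
\[
\int_E N(x,R)\,dm(x)\le CR^h\qquad\text{for every }R\ge1.
\]
In particular, $\delta(f,x)=h$ for $m$-almost every $x\in E$.
\item[\rm(b)] If $m_0$ is an $h$-conformal measure with $m_0(J_r(f))>0$, then $\delta(f,x)=h$ for $m_0$-almost every $x\in J(f)$.
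\end{itemize}
\end{thmC}

\begin{rem}
The base points in Theorems A--C lie in the Julia set. We do not determine $\delta(f,x)$ for $x$ in the Fatou set when a critical orbit is dense in $J(f)$. Nor do we settle the related question from \cite{AL08} of when a Julia set of zero area has dimension $h$.
\end{rem}

The proof of Theorem~B uses no distortion estimate. We first find a point whose tree of preimages satisfies Kraft's inequality: the sum of $|(f^n)'(w)|^{-h}$ over any antichain is at most $1$. If there were no such point, compactness would make the partial sums of $\Xi(h,\cdot)$ grow exponentially, whereas their integrals with respect to a conformal measure grow at most linearly. This comparison of growth rates is the one in Karush's proof of the Kraft--McMillan inequality \cite{Kar}, and the iteration we use is the Snell envelope of optimal stopping \cite{Sne}. We then show that any finite set of preimages can be traded for a larger antichain by going back one more step, which increases derivatives by a factor of at most $L$.

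Two techniques used below also appear, for transcendental maps, in the work of K.~Bara\'nski, B.~Karpi\'nska and A.~Zdunik \cite[Sections 4 and 5]{BKZ}. These are bounding sums over preimages by the total mass of a conformal measure, and obtaining a uniform integral estimate in Patterson's construction from the mass of further preimages.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notation}
We fix a rational map $f$ of degree $d\ge2$ and write $J=J(f)$. The open spherical disc with centre $z$ and radius $r$ is $B(z,r)$. We use freely that $J$ is completely invariant, and that $f^n(U)\supset J$ for all large $n$ whenever $U$ is open and meets $J$. Since $J$ contains repelling cycles, $L>1$.

\subsection*{The radial Julia set and conformal measures}

\begin{defn}
A point $z\in J$ belongs to the \emph{radial Julia set} $J_r(f)$ if there is $r>0$ such that, for infinitely many $n$, a holomorphic branch of $f^{-n}$ taking $f^n(z)$ to $z$ exists on $B(f^n(z),r)$.

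A compact set $X\subset J$ is \emph{hyperbolic} if $f(X)\subset X$ and $|(f^n)'|>1$ on $X$ for some $n$. The \emph{hyperbolic dimension} of $f$ is the supremum of the Hausdorff dimensions of such sets.
\end{defn}

\begin{defn}
Let $t>0$. A Borel probability measure $m$ on $J$ is \emph{$t$-conformal} if
\[
m(f(A))=\int_A|f'|^t\,dm
\]
whenever $A\subset J$ is Borel and $f|_A$ is injective.
\end{defn}

The same identity then holds for the iterates of $f$. Images of $m$-null sets are $m$-null, and hence $m$ has full support in $J$. Taking $A$ to be a single point, we see that the forward orbits of the critical values are $m$-null.

\begin{thm}[\cite{DU,Prz93,McM}]\label{thm:h}
The hyperbolic dimension $h$ of $f$ is positive and equals $\dim_HJ_r(f)$. There exists an $h$-conformal measure, and there is no $t$-conformal measure with $t<h$.
\end{thm}

\subsection*{Distortion}
Fix two distinct repelling cycles of period at least three, and $r_0>0$ so small that every disc of radius $r_0$ misses one of them. The image of such a disc under an inverse branch misses the same cycle. The Koebe theorems therefore take the following form.

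\begin{lem}\label{lem:koebe}
There is $K\ge2$ with the following property. If $r\le r_0$ and $g$ is a holomorphic branch of $f^{-n}$ on $B(y,r)$, then $|g'(y_1)|\le K|g'(y_2)|$ for all $y_1,y_2\in B(y,r/2)$, and
\[
g(B(y,r/2))\supset B\big(g(y),\,r|g'(y)|/K\big).
\]
\end{lem}

\subsection*{The tree of preimages}
For $x\in\clC$ let
\[
\TT(x)=\{(n,w):n\ge0,\ f^n(w)=x\}.
\]
For a vertex $a=(n,w)$ we call $n$ the \emph{depth} of $a$, and we write
\[
w(a)=w,\qquad D(a)=|(f^n)'(w)|.
\]
The root is $(0,x)$. The \emph{children} of $a$ are the vertices $a'=(n+1,w')$ with $f(w')=w$, and they satisfy $D(a')=|f'(w')|D(a)$. In particular,
\begin{equation}\label{eq:child}
D(a')\le L\,D(a)\qquad\text{if }x\in J.
\end{equation}
The \emph{subtree at $a$} consists of $a$ and all its descendants. It is a copy of $\TT(w(a))$ in which all values of $D$ are multiplied by $D(a)$. A set of vertices is an \emph{antichain} if the subtrees at its elements are pairwise disjoint.

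With this notation, $\Xi(t,x)=\sum_{a\in\TT(x)}D(a)^{-t}$. Restricting the sum to a subtree gives
\begin{equation}\label{eq:back}
\Xi(t,x)<\infty\quad\Longrightarrow\quad\Xi(t,w(a))<\infty\ \text{ for all }a\in\TT(x).
\end{equation}

\section{Auxiliary results}\label{sec:aux}

We begin with the known half of Theorem~A.

\begin{prop}\label{prop:lower}
For every $x\in\clC$ we have $\delta(f,x)\ge h$.
\end{prop}

\begin{proof}
Suppose that $\Xi(t,x)<\infty$. Then $x$ is not a critical value, so it is not an exceptional point, and its iterated preimages accumulate at every point of $J$. Let $X$ be a hyperbolic set. By expansion, there is $r\le r_0$ such that for all $y\in X$ and $n\ge1$, the branch $g$ of $f^{-n}$ taking $f^n(y)$ to $y$ exists on $B(f^n(y),r)$. Choose a finite set $F$ of iterated preimages of $x$ such that the discs $B(x',r/2)$, $x'\in F$, cover $X$.

Given $y$ and $n$, take $x'\in F\cap B(f^n(y),r/2)$ and put $w=g(x')$. By Lemma~\ref{lem:koebe}, $y$ lies in $B(w,Kr/|(f^n)'(w)|)$. Hence the discs of this form with $w\in f^{-n}(F)$ cover $X$. The sum of the $t$-th powers of their radii is
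\[
(Kr)^t\sum_{x'\in F}S_n(t,x'),
\]
which tends to $0$ by \eqref{eq:back}. Thus $\dim_HX\le t$, and so $h\le t$.
\end{proof}

The next lemma is the only place in the proof of Theorem~B where a conformal measure is used.

\begin{lem}\label{lem:mass}
If $m$ is $h$-conformal, then $\int S_n(h,x)\,dm(x)\le1$ for every $n\ge0$.
\end{lem}

\begin{proof}
The set $V$ of critical values of $f^n$ is finite and $m$-null. Divide $J\setminus V$ into countably many disjoint Borel sets $B_i$, each contained in a disc on which all $d^n$ branches $g$ of $f^{-n}$ are defined. By conformality, $\int_{B_i}|g'|^h\,dm=m(g(B_i))$. The sets $g(B_i)$ are pairwise disjoint, so summing over $i$ and $g$ gives the result.
\end{proof}

For a function $u:J\to(0,\infty]$ define
\[
\LL u(x)=\sum_{w\in f^{-1}(x)}|f'(w)|^{-h}u(w),\qquad x\in J.
\]
Then $\LL^n1=S_n(h,\cdot)$.

\begin{lem}\label{lem:lsc}
If $u$ is lower semicontinuous, then so is $\LL u$. For every $R$, the function $N(\cdot,R)$ is lower semicontinuous on $J$.
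\end{lem}

\begin{proof}
Let $x_k\to x$ in $J$. Since $f^n$ is an open map, each $w\in f^{-n}(x)$ is a limit of points $w_k\in f^{-n}(x_k)\subset J$. For fixed $n$ and large $k$, distinct points $w$ give distinct points $w_k$. The first assertion follows by taking $n=1$, because $|f'|^{-h}u$ is lower semicontinuous with values in $(0,\infty]$.

For the second, take finitely many vertices $(n,w)\in\TT(x)$ with $|(f^n)'(w)|<R$. For large $k$, the corresponding vertices $(n,w_k)\in\TT(x_k)$ are distinct and satisfy the same strict inequality.
\end{proof}

The following combinatorial fact lets us pass from antichains to arbitrary sets.

\begin{lem}\label{lem:tree}
Let $S$ be a finite non-empty set of vertices of a rooted tree in which every vertex has exactly $d$ children. Then there is an antichain $A$, consisting of children of elements of $S$, such that
\[
\#A\ge(d-1)\#S+1.
\]
\end{lem}

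\begin{proof}
The elements of $S$ have $d\,\#S$ children in total. Call such a child \emph{occupied} if the subtree at it meets $S$, and let $A$ be the set of those which are not occupied. If some $a'\in A$ were a proper descendant of some $a\in A$, then the parent of $a'$ would be an element of $S$ in the subtree at $a$. This is impossible, so $A$ is an antichain.

For each occupied child $a$, choose an element $\sigma(a)$ of $S$ of least depth in the subtree at $a$. Then the parent of $a$ is the nearest proper ancestor of $\sigma(a)$ which belongs to $S$, and $a$ is the next vertex on the path from this ancestor to $\sigma(a)$. So $\sigma(a)$ determines $a$. Moreover, an element of least depth in the whole set $S$ is not a value of $\sigma$. Hence there are at most $\#S-1$ occupied children, and $\#A\ge d\,\#S-(\#S-1)$.
\end{proof}

The last statement of this section is needed only for Theorem~C(b). It is a standard density point argument (compare \cite{DMNU,McM}), which we include in the form that we use.

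\begin{prop}\label{prop:radial}
Let $m_0$ and $m$ be $h$-conformal measures, and suppose that $m_0(J_r(f))>0$. If $Y\subset J$ is a Borel set with $f(Y)\subset Y$ and $m(Y)<1$, then $m_0(Y)=0$.
\end{prop}

\begin{proof}
For $r\le r_0$, let $\Lambda_r$ be the set of points which satisfy the definition of $J_r(f)$ with the radius $r$. These sets increase to $J_r(f)$ as $r\to0$. For $z\in\Lambda_r$, let $n_k\to\infty$ be the corresponding times, and put $\rho_k=r/(K|(f^{n_k})'(z)|)$. By Lemma~\ref{lem:koebe}, the map $f^{n_k}$ is injective on $B(z,\rho_k)$ with distortion at most $K$, and
\[
B(f^{n_k}(z),r/K^2)\subset f^{n_k}(B(z,\rho_k))\subset B(f^{n_k}(z),r/2).
\]
The last disc does not contain $J$, so $\rho_k\to0$. Every $h$-conformal measure $\mu$ has full support, and therefore
\begin{equation}\label{eq:shadow}
c^{-1}\rho_k^h\le\mu(B(z,\rho_k))\le c\rho_k^h,
\end{equation}
where $c$ depends only on $f$, $\mu$ and $r$. By \eqref{eq:shadow} and the Besicovitch covering theorem, any two $h$-conformal measures have the same null subsets of $J_r(f)$. In particular, every $h$-conformal measure gives positive mass to $J_r(f)$.

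The sets $J_r(f)$ and $f^{-1}(J_r(f))$ differ only by critical points, at which $|f'|=0$. So if an $h$-conformal measure gave positive mass to $J\setminus J_r(f)$, its normalized restriction to this set would again be $h$-conformal, contrary to the previous paragraph. Thus $m$ and $m_0$ are both carried by $J_r(f)$, and they are equivalent.

It remains to show that $m(Y)=0$. Otherwise, choose an $m$-density point $z\in J_r(f)$ of $Y$. By the forward invariance of $Y$ and \eqref{eq:shadow},
\[
m\big(B(f^{n_k}(z),r/K^2)\setminus Y\big)\le(r/\rho_k)^h\,m\big(B(z,\rho_k)\setminus Y\big)\longrightarrow0.
\]
Passing to a convergent subsequence of $f^{n_k}(z)$, we find a disc $U$ meeting $J$ with $m(U\setminus Y)=0$. For large $n$ we have $J\setminus Y\subset f^n((U\cap J)\setminus Y)$. Hence $m(Y)=1$, a contradiction.
\end{proof}

\section{Proof of Theorem B}\label{sec:B}

We first find a point at which Kraft's inequality holds.

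\begin{prop}\label{prop:kraft}
There exists $x_0\in J$ such that
\begin{equation}\label{eq:kraft}
\sum_{a\in A}D(a)^{-h}\le1\qquad\text{for every antichain }A\subset\TT(x_0).
\end{equation}
\end{prop}

\begin{proof}
For $u:J\to(0,\infty]$ put $\MM u=\max(u,\LL u)$. The operator $\MM$ preserves order and commutes with multiplication by positive constants. Let $u_k=\MM^k1$. Then $1=u_0\le u_1\le\cdots$, and each $u_k$ is lower semicontinuous by Lemma~\ref{lem:lsc}. By induction,
\begin{equation}\label{eq:upper}
u_k\le\sum_{n=0}^k\LL^n1,
\end{equation}
because this inequality for $k$ bounds both $u_k$ and $\LL u_k$ by $\sum_{n=0}^{k+1}\LL^n1$.

We claim that $\min_Ju_k=1$ for every $k$. The minimum is attained, since $J$ is compact and $u_k$ is lower semicontinuous. If the claim fails, there are $k$ and a finite $\lambda>1$ such that $\MM^k1\ge\lambda$ on $J$. Iterating, we get $u_{jk}\ge\lambda^j$ for all $j\ge1$. Let $m$ be an $h$-conformal measure, given by Theorem~\ref{thm:h}. Then \eqref{eq:upper} and Lemma~\ref{lem:mass} yield
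\[
\lambda^j\le\int u_{jk}\,dm\le jk+1\qquad\text{for all }j\ge1,
\]
which is false for large $j$. This proves the claim.

The sets $\{x\in J:u_k(x)\le1\}$ are therefore compact, non-empty and decreasing. Let $x_0$ be a point of their intersection.

It remains to check that
\[
\sum_{a\in A}D(a)^{-h}\le u_k(x)
\]
for every $x\in J$ and every antichain $A\subset\TT(x)$ whose elements have depth at most $k$. We use induction on $k$. If $A$ is empty or consists of the root, then the sum is at most $1$; this covers the case $k=0$. Otherwise $A$ is divided among the subtrees at the children $(1,w)$ of the root. Its part in each of them is an antichain of depth at most $k-1$ in $\TT(w)$. So the sum is at most
\[
\sum_{w\in f^{-1}(x)}|f'(w)|^{-h}u_{k-1}(w)=\LL u_{k-1}(x)\le u_k(x).
\]
This gives \eqref{eq:kraft} for finite antichains, and hence for all antichains.
\end{proof}

\begin{proof}[Proof of Theorem B]
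Let $x_0$ be given by Proposition~\ref{prop:kraft}. Applying \eqref{eq:kraft} to a single vertex, we get $D(a)\ge1$ for every $a\in\TT(x_0)$. In particular, no point $w(a)$ is a critical value, so every vertex of $\TT(x_0)$ has exactly $d$ children.

Let $R\ge1$. If $N(x_0,R)=0$, there is nothing to prove. Otherwise, let $S$ be any finite non-empty set of vertices $a$ with $D(a)<R$, and let $A$ be the antichain from Lemma~\ref{lem:tree}. By \eqref{eq:child}, we have $D(a)<LR$ for $a\in A$. Hence
\[
\big((d-1)\#S+1\big)(LR)^{-h}\le\sum_{a\in A}D(a)^{-h}\le1.
\]
Taking the supremum over $S$ gives the required bound.
\end{proof}

\begin{proof}[Proof of Theorem A]
For $t>h$, Theorem~B gives
\[
\Xi(t,x_0)\le\sum_{j=0}^\infty2^{-tj}N(x_0,2^{j+1})<\infty.
\]
By \eqref{eq:back} and Proposition~\ref{prop:lower}, we have $\delta(f,x)=h$ at every iterated preimage $x$ of $x_0$. These points are dense in $J$. Proposition~\ref{prop:lower} and Theorem~\ref{thm:h} complete the proof.
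\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:post}]
Let $U$ be the component in question. Since it meets $J$, it contains a point $x'=w(a)$ with $a\in\TT(x_0)$, and
\[
N(x',R)\le N(x_0,D(a)R)=O(R^h).
\]
Join $x$ to $x'$ by a finite chain of $q$ overlapping discs of radius at most $r_0/2$, whose doubles lie in $U$. All inverse branches of all iterates are defined on these doubles. Continuation along the chain gives a bijection from $\TT(x)$ to $\TT(x')$. By Lemma~\ref{lem:koebe}, it changes $D$ by a factor of at most $K^q$. Thus $N(x,R)\le N(x',K^qR)$.
\end{proof}

\section{Typical base points -- proof of Theorem C}\label{sec:C}

Throughout this section, $x_0$ is the point from Theorem~B and $\TT=\TT(x_0)$. We apply Patterson's construction to $\TT$. Using Lemma~\ref{lem:tree}, we then move a definite part of the mass onto antichains, where further preimages can be counted without repetition.

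For $a\in\TT$, define the integer $j(a)\ge0$ by $2^{j(a)}\le D(a)<2^{j(a)+1}$. Let
\[
\TT_j=\{a\in\TT:j(a)=j\},\qquad n_j=\#\TT_j.
\]
By Theorem~B, $n_j=O(2^{hj})$. By Proposition~\ref{prop:lower}, $\sum_jn_j2^{-tj}=\infty$ for $0<t<h$.

As in \cite{Pat}, we choose positive numbers $b_j$ such that
\begin{equation}\label{eq:b}
1\le\frac{b_{j+1}}{b_j}\le2^{h/2},\qquad\frac{b_{j+1}}{b_j}\to1,\qquad\sum_{j=0}^\infty b_jn_j2^{-hj}=\infty.
\end{equation}
To do so, put $b_0=1$ and divide the indices into consecutive finite blocks. On the $q$-th block, $q\ge1$, put $b_{j+1}=2^{h/(2q)}b_j$, and make the block so long that it contributes at least $1$ to the series.

For $h<s<h+1$ set
\[
\omega_j=b_j2^{-sj},\qquad p(a)=b_{j(a)}D(a)^{-s},\qquad Z_s=\sum_{a\in\TT}p(a),
\]
where the dependence of $\omega_j$ and $p(a)$ on $s$ is suppressed. By \eqref{eq:b},
\begin{equation}\label{eq:omega}
2^{-s(j-i)}\omega_i\le\omega_j\le2^{-(j-i)h/2}\omega_i\qquad\text{for }0\le i\le j.
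\end{equation}
By the definition of $j(a)$,
\begin{equation}\label{eq:p}
p(a)\le\omega_{j(a)}\le2^sp(a),\qquad Z_s\le\sum_{j=0}^\infty n_j\omega_j\le2^sZ_s.
\end{equation}
It follows that $Z_s<\infty$, and that $Z_s\to\infty$ as $s\to h$. Define probability measures on $J$ by
\[
\mu_s=\frac1{Z_s}\sum_{a\in\TT}p(a)\,\delta_{w(a)},
\]
where $\delta_w$ is the unit mass at $w$.

\begin{lem}\label{lem:conformal}
Every weak limit $m$ of $\mu_s$ along a sequence $s\to h$ is $h$-conformal.
\end{lem}

\begin{proof}
Let $U$ be a disc on which $f$ is injective, and let $g=(f|_U)^{-1}$. Take a continuous function $\varphi$ on $J$ with compact support in $U\cap J$. Extended by zero, $\varphi\circ g$ is continuous on $J$. For $a\in\TT$ with $w(a)\in f(U)$, let $a'$ be the child of $a$ with $w(a')=g(w(a))$. Apart from the root, every vertex whose point lies in $U$ arises exactly once in this way. Therefore
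\begin{multline*}
\int\varphi|f'|^s\,d\mu_s-\int\varphi\circ g\,d\mu_s\\
=\frac{\varphi(x_0)|f'(x_0)|^s}{Z_s}+\frac1{Z_s}\sum_{w(a)\in f(U)}\Big(\frac{b_{j(a')}}{b_{j(a)}}-1\Big)p(a)\varphi(w(a')).
\end{multline*}
On the support of $\varphi$, the function $|f'|$ is bounded away from $0$ and $\infty$. So $|j(a')-j(a)|$ is bounded in all non-zero terms. Given $\varepsilon>0$, it follows from \eqref{eq:b} and the finiteness of the sets $\TT_j$ that the bracket has modulus less than $\varepsilon$ in all but finitely many of these terms. Since $Z_s\to\infty$, the right-hand side tends to $0$. Thus
\[
\int\varphi|f'|^h\,dm=\int\varphi\circ g\,dm,
\]
which gives the conformality relation for Borel subsets of $U\cap J$.

Now let $c\in J$ be a critical point and let $q\ge1$ be an integer. Choose a disc $U$ around $c$ on which $|f'|\le2^{-q}$. Every $a$ with $w(a)\in f(U)$ has a child $a'$ with $w(a')\in U$, and then $j(a')\le j(a)-q$. By \eqref{eq:omega} and \eqref{eq:p}, we have $p(a)\le2^{s-qh/2}p(a')$. Hence $\mu_s(f(U))\le2^{s-qh/2}$. Since $f(U)$ is open, we get $m(\{f(c)\})\le2^{h-qh/2}$ for every $q$, so $m(\{f(c)\})=0$. This is the conformality relation for the set $\{c\}$.

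Any Borel set on which $f$ is injective is a countable disjoint union of sets of these two kinds, so the lemma follows.
\end{proof}

By Lemma~\ref{lem:tree}, for each $j$ there is an antichain $A_j$ consisting of exactly $n_j$ children of elements of $\TT_j$; it is empty if $n_j=0$. The sets $A_j$ are pairwise disjoint, since a vertex has only one parent. Fix an integer $l$ with $2^l\ge2L$. By \eqref{eq:child},
\begin{equation}\label{eq:Aj}
D(a)<2^{j+l}\qquad\text{for }a\in A_j.
\end{equation}
Define
\[
\nu_s=\frac1{Z_s}\sum_{j=0}^\infty\omega_j\sum_{a\in A_j}\delta_{w(a)}.
\]

\begin{lem}\label{lem:nu}
For $h<s<h+1$ we have $\nu_s(J)\ge1$ and $\nu_s\le2^{s(l+1)}\mu_s$. Moreover,
\[
\int N(x,2^i)\,d\nu_s(x)\le\frac{2^{s(i+l+1)}}{1-2^{-h/2}}\qquad\text{for every integer }i\ge0.
\]
\end{lem}

\begin{proof}
The first inequality follows from \eqref{eq:p}, since $\#A_j=n_j$. If $a\in A_j$, then $j(a)<j+l$ by \eqref{eq:Aj}. So \eqref{eq:omega} and \eqref{eq:p} give
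\[
\omega_j\le2^{sl}\omega_{j+l}\le2^{sl}\omega_{j(a)}\le2^{s(l+1)}p(a).
\]
As the sets $A_j$ are disjoint, this proves the second inequality.

Let $a\in A_j$. By \eqref{eq:Aj}, each vertex counted by $N(w(a),2^i)$ corresponds to a vertex of the subtree at $a$ on which $D<2^{i+j+l}$. For fixed $j$ these subtrees are disjoint, because $A_j$ is an antichain. Hence
\[
\sum_{a\in A_j}N(w(a),2^i)\le\sum_{k<i+j+l}n_k.
\]
Put $j_k=\max(0,k-i-l)$, so that $0\le k-j_k\le i+l$. Changing the order of summation and using \eqref{eq:omega}, we obtain
\begin{align*}
\int N(x,2^i)\,d\nu_s(x)&\le\frac1{Z_s}\sum_{k=0}^\infty n_k\sum_{j\ge j_k}\omega_j
\le\frac1{(1-2^{-h/2})Z_s}\sum_{k=0}^\infty n_k\omega_{j_k}\\
&\le\frac{2^{s(i+l)}}{(1-2^{-h/2})Z_s}\sum_{k=0}^\infty n_k\omega_k.
\end{align*}
The last sum is at most $2^sZ_s$ by \eqref{eq:p}.
\end{proof}

\begin{proof}[Proof of Theorem C]
Choose a sequence $s\to h$ along which $\mu_s\to m$ and $\nu_s\to\nu$ weakly. By Lemma~\ref{lem:conformal}, the measure $m$ is $h$-conformal. By Lemma~\ref{lem:nu}, we have $\nu(J)\ge1$ and $\nu\le2^{h(l+1)}m$. The function $N(\cdot,2^i)$ is non-negative and lower semicontinuous by Lemma~\ref{lem:lsc}, so the integral estimate passes to the limit:
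\[
\int N(x,2^i)\,d\nu(x)\le\frac{2^{h(i+l+1)}}{1-2^{-h/2}}.
\]
Let $\psi=d\nu/dm$ and $E=\{\psi\ge1/2\}$. Since $\int\psi\,dm\ge1$, we have $m(E)>0$. Given $R\ge1$, choose $i$ with $R\le2^i<2R$. Then
\[
\int_EN(x,R)\,dm(x)\le2\int N(x,2^i)\,d\nu(x)\le\frac{2^{h(l+2)+1}}{1-2^{-h/2}}\,R^h.
\]
This is the estimate in (a).

It follows that $\sum_{i\ge0}2^{-ti}N(x,2^i)<\infty$ for $m$-almost every $x\in E$ and every rational $t>h$. In particular, $\TT(x)$ has only finitely many vertices with $D<1$. For $m$-almost every $x$ none of them has $D=0$, because the forward orbits of the critical values are $m$-null. Hence $\Xi(t,x)<\infty$. Together with Proposition~\ref{prop:lower}, this gives $\delta(f,x)=h$ and proves (a).

To prove (b), consider the Borel set $Y=\{x\in J:\delta(f,x)>h\}$. By \eqref{eq:back}, we have $f(Y)\subset Y$, and by (a), we have $m(Y)<1$. Proposition~\ref{prop:radial} gives $m_0(Y)=0$. In view of Proposition~\ref{prop:lower}, this proves (b).
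\end{proof}

\end{document}
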